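\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\JS}{\mathrm{JS}}
\renewcommand{\Re}{\mathrm{Re}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Swan}{Swan}
\DeclareMathOperator{\Artin}{Artin}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
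\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[A reciprocity law for $L$-packets]{A reciprocity law for twisted gamma factors of $L$-packets of odd special orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a $p$-adic field, with $p$ arbitrary, and let $\tau$ be a tempered representation of $\GL_{2n+2m+1}(F)$.
We integrate the $\gamma$-factor twisted by $\tau$ over the tempered $L$-parameters of $\SO_{2n+1}$ of bounded depth, against the Plancherel measure.
We prove that the result is the exterior square $\gamma$-factor of $\tau$ times a dual integral for $\SO_{2m+1}$.
For supercuspidal $\tau$ this is an identity between root numbers, conductor by conductor.
The case $m=0$ characterizes the endoscopic lifts from $\SO_{2n+1}$ together with the formal degrees.
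\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper establishes an exact relation between the twisted $\gamma$-factors of the $L$-packets of two split odd special orthogonal groups of arbitrary ranks.

We begin with the objects involved.
Let $F$ be a $p$-adic field with Weil group $W_F$.
By Arthur's work \cite{Art13}, the tempered $L$-packets of $\SO_{2n+1}(F)$ are indexed by the set $\Phi_n$ of $2n$-dimensional symplectic representations of $W_F\times\SL_2(\C)$ which are bounded on $W_F$.
Two kinds of $\gamma$-factors are attached to $\phi\in\Phi_n$.
The twisted factors $\gamma(s,\phi\otimes\tau,\psi)$ determine $\phi$ as $\tau$ varies.
The adjoint factor gives the Plancherel measure
\[
d\mu_{n,\psi}(\phi)=\frac{|\gamma^{*}(0,\Ad\circ\phi,\psi)|}{|S_\phi|}\,d\phi
\]
(see Section \ref{subsec:parameters}).
In particular, the mass of a discrete parameter is the formal degree of the members of its packet, as conjectured in \cite{HII08} and proved in \cite{ILM17}.

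For simple supercuspidal representations both factors can be computed, and so can the parameter.
This was done for odd $p$ in \cite{Adr16,Oi19}, and for all $p$ by Adrian, Henniart, Kaplan and Oi \cite{AHKO}, who pin down the parameter by comparing what the two factors say about it.
Tam \cite{Tam26} treats epipelagic representations by means of types.
When $p$ is small, however, $\Phi_n$ contains a great many wild parameters which do not come from characters of tori, and a computation family by family is not practical.
This leads to the following question.
\begin{quote}
Is there a law which ties the twisted $\gamma$-factors to the adjoint $\gamma$-factors on the whole of $\Phi_n$, in every depth and for every $p$?
\end{quote}

There is such a law, and it involves a second orthogonal group.
By the depth of a parameter we mean the largest slope of its restriction to $W_F$.
Let $\Phi_n^d\subset\Phi_n$ be the compact set of parameters of depth at most $d$.
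The set $\Phi_0$ is a point of mass $1$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro}
Let $n,m,d\geq0$ be integers.
Let $\tau$ be a tempered representation of $W_F\times\SL_2(\C)$ of dimension $2n+2m+1$ and depth at most $d$.
Then, for $\frac12<\Re(s)<1$,
\begin{multline}\label{eq:main}
\int_{\Phi_n^d}\gamma(s,\phi\otimes\tau,\psi)\,d\mu_{n,\psi}(\phi)\\
=\gamma(2s-1,\wedge^2\tau,\psi)\int_{\Phi_m^d}\gamma(\tfrac32-s,\phi'\otimes\tau^\vee,\psi)\,d\mu_{m,\psi}(\phi').
\end{multline}
\end{thm}

When $\tau$ is irreducible on $W_F$, the bound on the depth can be removed.
Take $\psi$ of level $0$, write $\varepsilon(\sigma)=\varepsilon(\frac12,\sigma,\psi)$, and put
\[
E_n(c,\tau):=q^{-c/4}\int_{\{\phi\in\Phi_n\,\mid\,\Artin(\phi\otimes\tau)=c\}}\varepsilon(\phi\otimes\tau)\,d\mu_{n,\psi}(\phi)\qquad(c\in\Z).
\]

\begin{thm}[Corollaries \ref{cor:root} and \ref{cor:vanishing}, Theorem \ref{thm:unique}]\label{thm:intro2}
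\leavevmode
\begin{enumerate}
\item
Let $\tau$ be an irreducible unitary representation of $W_F$ of dimension $2n+2m+1\geq3$. Then
\[
E_n(c,\tau)=\varepsilon(\wedge^2\tau)\,E_m(c',\tau^\vee)
\quad\text{whenever}\quad c+c'=2\Artin(\wedge^2\tau).
\]
\item
The left-hand side of \eqref{eq:main} vanishes for every tempered $\tau$ of depth at most $d$ whose dimension is odd and less than $2n$.
\item
Among the finite complex measures on the tempered representations of $\PGL_{2n}(F)$ of depth at most $d$, only $\mu_{n,\psi}$ satisfies \eqref{eq:main} with $m=0$ for all $\tau$.
\end{enumerate}
\end{thm}

By (3), the identity alone decides which tempered representations of $\GL_{2n}(F)$ are lifts from $\SO_{2n+1}$, and what the formal degrees of the discrete packets are.

The shape of \eqref{eq:main} was suggested by Hori's duality \cite{Hor13} between gauge theories with groups $\Sp_{2n}$ and $\Sp_{2m}$ and $2n+2m+1$ flavors.
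Its relatives among special functions are Gustafson's Mellin--Barnes integrals \cite{Gus94} and Rains's transformations \cite{Rai10}.
In these identities $\tau$ is in effect a sum of characters, and $\phi$ runs over the characters of a torus.
For $\GL_2$, analogues of Barnes's lemma over finite and $p$-adic fields go back to Helversen-Pasotto \cite{HP78} and Li \cite{Li83}.
In Theorem \ref{thm:intro} the integrals include all wild discrete packets, and $\tau$ may be any supercuspidal parameter, including a primitive one.
We have not found an earlier statement of this kind.

We now sketch the proof, which takes place on general linear groups.
A generic representation of $\GL_r(F)$ of depth at most $d$ contains the Gelfand--Graev character modulo $\mfp^{d+1}$ exactly once.
The corresponding Whittaker function is a variant of Howe's vectors (see \cite{Bar95}); the compact subgroups are, up to conjugation, those used by Raskin \cite{Ras21} for loop groups.
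This function behaves like the Bessel function of a finite general linear group, and our formulas for $\gamma$-factors are modelled on those over finite fields (see \cite{YZ18}).
Using Duhamel's Plancherel formula for the Shalika model \cite{Duh19}, we express the left-hand side of \eqref{eq:main} as a Shalika integral of this function for $\tau$ along one Bruhat cell.

The key step concerns the Jacquet--Shalika integral for $\GL_{2k+1}$.
For each decomposition $k=n+m$ we find test data for which this integral collapses to the Shalika integral of rank $m$, while its dual collapses to the one of rank $n$.
The local functional equation then gives \eqref{eq:main}.

Let us state the limits of the result.
It does not compute the parameter of an individual supercuspidal representation from its inducing datum.
We also prove nothing for $\SO_{2n}$, although its Plancherel measure is now known \cite{BP25}.
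Two of our inputs are cited from preprints: \cite[Th\'eor\`eme 1.3]{Duh19}, and the functional equation for principal series in \cite{JLST}.
The latter enters only in Appendix \ref{sec:appendix}, where we identify the Jacquet--Shalika factor with the Artin factor.

\medbreak
\noindent\textbf{Notation.}\quad
We write $\mcO$, $\mfp$ and $q$ for the ring of integers of $F$, its maximal ideal and the order of its residue field.
A character $\psi$ of $F$ has level $M$ if it is trivial on $\mfp^M$ and not on $\mfp^{M-1}$.
We give $F$ the self-dual measure.
Each algebraic group below is defined over $\Z$, and carries the right Haar measure attached to a generator of its invariant top forms over $\Z$.

In $G_r:=\GL_r(F)$, let $U_r$ be the upper triangular unipotent subgroup, $\overline B_r$ the lower triangular subgroup, and $w_r$ the antidiagonal permutation matrix.
Let $P_r=G_{r-1}\ltimes V_r$ be the subgroup of matrices with last row $(0,\dots,0,1)$.
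We put $\psi(u):=\psi(\sum_iu_{i,i+1})$ for $u\in U_r$.
Whittaker models are denoted by $\mcW(\pi,\psi)$, right translation by $\rho$, and the standard column vectors by $e_i$.
An irreducible representation of $G_r$ and its $L$-parameter are denoted by the same letter.

\section{$L$-parameters of $\SO_{2n+1}$ and the Shalika model}

\subsection{The Plancherel measure}\label{subsec:parameters}

We normalize $\mu_{n,\psi}$ as in \cite[Sections 1.1 and 1.2]{Duh19}.
Thus $\gamma^*$ is the regularized value at $0$.
The measure $d\phi$ does not depend on $\psi$; on each connected component of $\Phi_n$ it comes from a Haar measure on the torus of unramified twists.
On discrete parameters it is the counting measure, and there $S_\phi$ is the centralizer of $\phi$ in $\Sp_{2n}(\C)$.

We fix $d\geq0$.
The set $\Phi_n^d$ is a finite union of connected components of $\Phi_n$.
For tempered $\tau$, the function $\gamma(s,\phi\otimes\tau,\psi)$ is continuous on $\{\Re(s)<1\}\times\Phi_n^d$ and holomorphic in $s$.
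Hence
\[
I_n(s,\tau,\psi):=\int_{\Phi_n^d}\gamma(s,\phi\otimes\tau,\psi)\,d\mu_{n,\psi}(\phi)
\]
is holomorphic for $\Re(s)<1$.

\begin{lem}\label{lem:psi}
If \eqref{eq:main} holds for one $\psi$, then it holds for all.
Moreover, $I_n(s,\tau,\psi^{-1})=I_n(s,\tau,\psi)$.
\end{lem}

\begin{proof}
Replacing $\psi(x)$ by $\psi(ax)$ multiplies $\gamma(s,\sigma,\psi)$ by $\det\sigma(a)|a|^{(s-1/2)\dim\sigma}$.
So it multiplies $\mu_{n,\psi}$ by $|a|^{-n(2n+1)/2}$.
Put $N=2n+2m+1$.
Each side of \eqref{eq:main} is multiplied by $\det\tau(a)^{2n}$ and by a power of $|a|$.
The exponents are
\[
2nN(s-\tfrac12)-\tfrac{n(2n+1)}2
\quad\text{and}\quad
(n+m)N(2s-\tfrac32)+2mN(1-s)-\tfrac{m(2m+1)}2,
\]
and they are equal.
The second assertion is the case $a=-1$ of the computation for the left-hand side.
\end{proof}

From now until Section \ref{subsec:main}, \emph{$\psi$ has level $M:=d+1$}.
We put $Q:=q^M$, so that $\vol(\mcO)=Q^{1/2}$ and $\vol(\mfp^M)=Q^{-1/2}$.
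Let $K_r:=1+\Mat_r(\mfp^M)$.
The correspondence for $G_r$ preserves depth \cite{ABPS16}.
Hence an irreducible representation of $G_r$ has a nonzero $K_r$-fixed vector if and only if its parameter has depth at most $d$.

\subsection{The Shalika subgroup}

Let $\eta=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and $A=F[\eta]\subset\Mat_2(F)$.
The Shalika subgroup is $H_k:=\GL_k(A)\subset G_{2k}$.
It is the centralizer of $\diag(\eta,\dots,\eta)$.
For $x\in H_k$ write $\det_A(x)=a(1+b\eta)$, and put
\[
\nu(x):=|a|=|\det x|^{1/2},\qquad\theta(x):=\psi(b).
\]
The character $\theta$ agrees with $\psi$ on $H_k^+:=H_k\cap U_{2k}$.
For a function $f$ on $G_{2k}$ with $f(ug)=\psi(u)f(g)$ for $u\in U_{2k}$, we put
\[
\Sh_k(f):=\int_{H_k^+\backslash H_k}f(x)\theta(x)^{-1}\,dx,\qquad
\beta(f):=\int_{H_k^+\backslash(H_k\cap P_{2k})}f(x)\theta(x)^{-1}\,dx.
\]
The $U_{2k}$-conjugacy class of $\diag(\eta,\dots,\eta)$ is closed, as it is an orbit of a unipotent group.
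So $U_{2k}H_k$ is closed, and $\Sh_k(f)$ converges when $f$ is smooth with compact support modulo $U_{2k}$.

\subsection{Result of Duhamel}

For tempered $\pi$, we give $\mcW(\pi,\psi)$ the invariant norm $\|W\|^2=\int_{U_r\backslash P_r}|W|^2$.
We regard each $\phi\in\Phi_n$ as a representation of $G_{2n}$.

\begin{thm}[{\cite[Th\'eor\`eme 1.3]{Duh19}}]\label{thm:Duhamel}
For $\xi\in C_c^\infty(G_{2n})$,
\[
\int_{H_n}\xi(x)\theta(x)^{-1}\,dx
=\int_{\Phi_n}\sum_{W}\beta(W)\,\overline{\beta(\rho(\bar\xi)W)}\,d\mu_{n,\psi}(\phi),
\]
where $W$ runs over an orthonormal basis of $\mcW(\phi,\psi)$.
\end{thm}

\section{Howe functions}

Let $J_r:=(U_r\cap\GL_r(\mcO))K_r$.
The formula $\psi(j):=\psi(\sum_ij_{i,i+1})$ defines a character of $J_r$.
We call $f\colon G_r\to\C$ a \emph{Howe function} if
\[
f(ugj)=\psi(u)\psi(j)f(g)\qquad(u\in U_r,\ j\in J_r).
\]
Let $\delta_r$ be the Howe function supported on $U_rJ_r=U_r(\overline B_r\cap K_r)$ with $\delta_r(1)=1$.

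Let $f$ be left $(U_r,\psi)$-equivariant and right $K_r$-invariant.
Using $U_r\cap K_r$, we see that for $t$ diagonal and $\kappa\in\GL_r(\mcO)$,
\begin{equation}\label{eq:dominant}
f(t\kappa)\neq0\ \Longrightarrow\ |t_1|\leq\dots\leq|t_r|.
\end{equation}

\subsection{Restriction to the mirabolic subgroup}

\begin{lem}\label{lem:mirabolic}
For a smooth representation $X$ of $P_r$, the $(J_r\cap P_r,\psi)$-eigenspace of $X$ is isomorphic to the twisted Jacquet module $X_{U_r,\psi}$.
\end{lem}

\begin{proof}
By \cite[Proposition 3.2]{BZ77}, $\Hom_{P_r}(\cInd_{U_r}^{P_r}\psi,X)\cong X_{U_r,\psi}$.
So it suffices to show that $\cInd_{J_r\cap P_r}^{P_r}\psi\cong\cInd_{U_r}^{P_r}\psi$.
This is trivial for $r=1$.

For $r>1$ we have $J_r\cap P_r=J_{r-1}\ltimes V_r(\mcO)$.
The characters of $V_r$ extending $\psi|_{V_r(\mcO)}$ correspond to the row vectors congruent to $(0,\dots,0,1)$ modulo $\mfp^M$.
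They form one $J_{r-1}$-orbit, with stabilizer $J_{r-1}\cap P_{r-1}$.
The Fourier transform on $V_r$ therefore gives
\[
\cInd_{J_r\cap P_r}^{J_{r-1}V_r}\psi\cong\cInd_{(J_{r-1}\cap P_{r-1})V_r}^{J_{r-1}V_r}\psi.
\]
Induce to $P_r$, passing through $P_{r-1}V_r$ on the right, and use induction on $r$.
\end{proof}

\begin{prop}\label{prop:Howe}
Let $\pi$ be an irreducible generic representation of $G_r$.
Then $\mcW(\pi,\psi)$ contains a nonzero Howe function if and only if $\pi$ has depth at most $d$.
In that case it contains a unique Howe function $W_\pi$ with $W_\pi(1)=1$.
This function spans the $(J_r\cap P_r,\psi)$-eigenspace, and it agrees with $\delta_r$ on $P_r$.
\end{prop}

\begin{proof}
A Howe function is $K_r$-fixed, which gives one direction.

Conversely, let $W\neq0$ be $K_r$-fixed.
After translating by $\GL_r(\mcO)$, we have $W(t)\neq0$ for some diagonal $t$.
By \eqref{eq:dominant}, $\rho(t)W$ is fixed by $\overline B_r\cap K_r$.
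Its projection to the $(J_r,\psi)$-eigenspace is therefore an average over $U_r\cap J_r$, and takes the value $W(t)\neq0$ at $1$.

By Lemma \ref{lem:mirabolic}, the $(J_r\cap P_r,\psi)$-eigenspace is a line.
The Kirillov model of $\pi$ contains $\delta_r|_{P_r}$, which must span this line.
\end{proof}

\begin{lem}\label{lem:Shalika-support}
\leavevmode
\begin{enumerate}
\item
We have $H_k\cap U_{2k}J_{2k}=H_k^+(H_k\cap\overline B_{2k}\cap K_{2k})$, and $\delta_{2k}=\theta$ on this set.
Consequently,
\[
\Sh_k(\delta_{2k})=Q^{-k^2/2},\qquad\beta(\delta_{2k})=Q^{-k(k-1)/2}.
\]
\item
Every $(J_{2k}\cap P_{2k},\psi)$-eigenvector in $\Sigma_k:=\cInd_{H_k\cap P_{2k}}^{P_{2k}}\theta$ is supported in $H_kJ_{2k}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $x=ub\in H_k$, with $u\in U_{2k}$ and $b\in\overline B_{2k}\cap K_{2k}$.
In terms of $2\times2$ blocks, write $u=u_1u_0$ with $u_1$ block unipotent and $u_0$ block diagonal.
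Then $u_0\in H_k$.
The block triangular decomposition $x=u_1\cdot u_0b$ is unique, and conjugation by $\diag(1+\eta,\dots,1+\eta)$ fixes $x$.
So this conjugation fixes both factors, and $u,b\in H_k$.
The two volumes follow, since $H_k\cap\overline B_{2k}$ has dimension $k^2$ and its intersection with $P_{2k}$ has dimension $k^2-k$.

(2) By (1), there is a nonzero eigenvector supported on $(H_k\cap P_{2k})(J_{2k}\cap P_{2k})$.
By Lemma \ref{lem:mirabolic}, it is enough to prove that $(\Sigma_k)_{U_{2k},\psi}$ is a line.
This is clear for $k=1$.
For $k>1$ we take twisted coinvariants in two steps, ignoring twists by powers of $|\det|$.
Let $V_r^{\mathrm{odd}}\subset V_r$ consist of the columns supported in the odd rows.

We have $H_k\cap V_{2k}=V_{2k}^{\mathrm{odd}}$.
The characters of $V_{2k}$ extending $\theta$ correspond to the rows $(0,*,\dots,0,*,1)$.
They form one orbit under $H_k\cap P_{2k}$, and the stabilizer of $(0,\dots,0,1)$ has image $H_{k-1}V_{2k-1}^{\mathrm{odd}}$ in $P_{2k-1}$.
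Hence
\[
(\Sigma_k)_{V_{2k},\psi}\cong\cInd_{H_{k-1}V_{2k-1}^{\mathrm{odd}}}^{P_{2k-1}}\theta,
\]
where $\theta$ is trivial on $V_{2k-1}^{\mathrm{odd}}$.

The nontrivial characters of $V_{2k-1}/V_{2k-1}^{\mathrm{odd}}$ form one $H_{k-1}$-orbit.
It contains $\psi$, whose stabilizer is $H_{k-1}\cap P_{2k-2}$.
So the $(V_{2k-1},\psi)$-coinvariants of the last representation are $\Sigma_{k-1}$, and we conclude by induction.
\end{proof}

\subsection{Spectral expansion of the Shalika integral}

Put $\langle f,f'\rangle:=\int_{U_r\backslash G_r}f\overline{f'}$.
For a Howe function $f$ of compact support modulo $U_r$, and $\pi$ tempered of depth at most $d$, put
\[
\hat f(\pi):=\langle f,W_\pi\rangle/\langle\delta_r,\delta_r\rangle.
\]
Thus $\hat\delta_r=1$.

\begin{prop}\label{prop:Shalika}
The function $\hat f$ is continuous.
We have $\mu_{n,\psi}(\Phi_n^d)=Q^{n/2}$, and for $r=2n$,
\[
\int_{\Phi_n^d}\hat f\,d\mu_{n,\psi}=Q^{n(n+1)/2}\Sh_n(f).
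\]
\end{prop}

\begin{proof}
We drop the subscripts.
The map $\xi\mapsto\int_U\xi(u\,\cdot)\psi(u)^{-1}du$ from $\cInd_{J\cap P}^P\psi$ to $\cInd_U^P\psi$ is nonzero.
It is surjective, because its target is irreducible.
Inducing to $G$ and averaging on the right over $J$, we find $\xi\in C_c^\infty(G)$ with
\[
f(g)=\int_U\xi(ug)\psi(u)^{-1}du,\qquad
\xi(j'gj)=\psi(j')\psi(j)\xi(g)\quad(j'\in J\cap P,\ j\in J).
\]

On $\mcW(\pi,\psi)$, the operator $\rho(\bar\xi)$ factors through the orthogonal projection onto the Howe functions.
Its image lies in the $(J\cap P,\psi)$-eigenspace.
By Proposition \ref{prop:Howe}, it vanishes if $\pi$ has depth greater than $d$.
Otherwise, evaluating at $1$, we get
\[
\rho(\bar\xi)W_\pi=\overline{\langle f,W_\pi\rangle}\,W_\pi.
\]
In particular $\overline{\langle f,W_\pi\rangle}=\Tr\pi(\bar\xi)$, which is continuous in $\pi$.

Now let $r=2n$.
Since $W_\pi=\delta$ on $P$, we have $\|W_\pi\|^2=Q^{-n(2n-1)/2}$ and $\beta(W_\pi)=Q^{-n(n-1)/2}$.
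So Theorem \ref{thm:Duhamel} reads
\begin{equation}\label{eq:spectral}
\int_H\xi(x)\theta(x)^{-1}dx=Q^{n/2}\int_{\Phi_n^d}\langle f,W_\phi\rangle\,d\mu_{n,\psi}(\phi).
\end{equation}
Take for $\xi$ the character $\psi$ of $J$, extended by zero.
The left-hand side is $\vol(H\cap J)=1$, and $\langle f,W_\phi\rangle=\vol(J)=Q^{-n}$.
This gives the mass of $\Phi_n^d$.

For general $f$, put $\alpha(g):=\int_H\xi(g^{-1}x)\theta(x)^{-1}dx$.
By Fubini's theorem,
\[
\Sh_n(f)=\int_{H^+\backslash U}\alpha(u)\psi(u)\,du.
\]
The set $PH$ is closed: it consists of the matrices whose last row vanishes in the odd columns.
Hence $\bar\alpha|_P$ lies in $\Sigma_n$, and it is a $(J\cap P,\psi)$-eigenvector.
By Lemma \ref{lem:Shalika-support}, the integrand is supported on $U\cap HJ=H^+(U\cap J)$, where it equals $\alpha(1)$.

Now $\alpha(1)$ is the left-hand side of \eqref{eq:spectral}.
So $\int\hat f\,d\mu_{n,\psi}$ equals $\Sh_n(f)$ times a constant independent of $f$.
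Taking $f=\delta$ shows that the constant is $Q^{n/2}\cdot Q^{n^2/2}$.
\end{proof}

\subsection{Howe functions on a Bruhat cell}\label{subsec:cell}

Let $0\leq r<N$, and let $W$ be a Howe function on $G_N$.
Then
\[
b_r(h):=W\begin{pmatrix}0&1_{N-r}\\h&0\end{pmatrix}
\]
is a Howe function on $G_r$.
Let $b_r^{(l)}$ be its restriction to $\{|\det h|=q^l\}$, extended by zero.
By \eqref{eq:dominant} for $W$, if $b_r(t\kappa)\neq0$ then $1\leq|t_1|\leq\dots\leq|t_r|$.
Hence $b_r^{(l)}$ vanishes for $l<0$.
For each $l$, its support lies in a compact subset of $U_r\backslash G_r$ which does not depend on $W$.

\begin{lem}\label{lem:cell}
Let $h\in G_r$.
Let $g'\in G_{N-r}$ have first column $e_1$, and let $y\in\Mat_{r,N-r}(F)$ have first column $0$.
Then
\[
W\begin{pmatrix}0&g'\\h&hy\end{pmatrix}=
\begin{cases}
\delta_{N-r}(g')\,b_r(h)&\text{if $y$ has entries in $\mcO$,}\\
0&\text{otherwise.}
\end{cases}
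\]
\end{lem}

\begin{proof}
Call the matrix $g$.
If $y$ is integral and $g'=uj\in U_{N-r}J_{N-r}$, the formula follows from
\[
g=\begin{pmatrix}u&0\\0&1_r\end{pmatrix}\begin{pmatrix}0&1_{N-r}\\h&0\end{pmatrix}\begin{pmatrix}1_r&y\\0&j\end{pmatrix}.
\]
It remains to show that $W(g)\neq0$ forces $y$ to be integral and $g'$ to lie in $U_{N-r}J_{N-r}$.
We prove this for all $g$ of the given shape such that $ge_{r+l}=e_l$ for $1\leq l\leq a$, by descending induction on $a$.
The case $a=N-r$ is trivial, and the case $a=1$ is what we want.

Let $1\leq a<N-r$, and put $i=r+a$.
Let $z$ be any row vector with $z_l\in\mfp^M$ for $l\leq r$, with $z_l=0$ for $r<l\leq i$, and with $z_l\in\mcO$ for $l>i$.
Then $j=1+e_iz$ lies in $J_N$, and $\psi(j)=\psi(z_{i+1})$.
The first $a$ entries of $zg^{-1}$ vanish, so $gjg^{-1}=1+e_azg^{-1}$ lies in $U_N$.
Its character is $\psi(zv)$, where $v=g^{-1}e_{a+1}$.
As $W(g)\neq0$, the two characters agree for all $z$.
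Thus
\[
v_l\in\mcO\quad(l\leq r),\qquad v_{i+1}\in1+\mfp^M,\qquad v_l\in\mfp^M\quad(l>i+1).
\]

Let $j'\in J_N$ be the identity matrix with its column $i+1$ replaced by $v-\sum_{r<l\leq i}v_le_l$.
Then $gj'e_{i+1}$ is $e_{a+1}$ plus a combination of $e_1,\dots,e_a$.
So there is $u\in U_N$, differing from the identity only in column $a+1$, with $ugj'e_{i+1}=e_{a+1}$.
The matrix $ugj'$ has the same shape as $g$, with the same $h$, and it satisfies the hypothesis for $a+1$.
Its block $g'$ lies in the same $(U_{N-r},J_{N-r})$-double coset as the old one.
Its block $y$ is integral if and only if the old one is.
This completes the induction.
\end{proof}

\section{Twisted and exterior square gamma factors}\label{sec:gamma}

In this section $k=n+m\geq1$ and $N=2k+1$.
We let $\tau$ be an irreducible generic representation of $G_N$ of depth at most $d$.
The functions $b_r$ are those attached to $W_\tau$.

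\subsection{The twisted $\gamma$-factors}

\begin{prop}\label{prop:RS}
Let $n\geq1$, and let $\pi$ be a tempered representation of $G_{2n}$ of depth at most $d$.
For $\Re(s)\ll0$,
\[
\gamma(s,\pi^\vee\otimes\tau,\psi)=Q^{2nm}\sum_{l\geq0}q^{l(s+m-1/2)}\,\widehat{b_{2n}^{(l)}}(\pi).
\]
\end{prop}

\begin{proof}
Let $W\in\mcW(\tau,\psi)$ and $W'\in\mcW(\pi^\vee,\psi^{-1})$.
We use the functional equation \cite[Theorem 2.7]{JPSS83}, substituting $h=w_{2n}{}^tg^{-1}$ in the dual integral.
It says that
\begin{multline*}
\int_{U_{2n}\backslash G_{2n}}\int W\begin{pmatrix}0&1_{2m+1}\\h&hy\end{pmatrix}W'(h)|\det h|^{s+m-1/2}\,dy\,dh\\
=\gamma(s,\pi^\vee\otimes\tau,\psi)\int_{U_{2n}\backslash G_{2n}}W\begin{pmatrix}g&0\\0&1_{2m+1}\end{pmatrix}W'(g)|\det g|^{s-m-1/2}\,dg.
\end{multline*}
Here $y$ runs over the $2n\times(2m+1)$ matrices with first column $0$.
The sign $\det\pi(-1)^{N-1}$ is trivial because $N$ is odd.

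Take $W=W_\tau$ and $W'=\overline{W_\pi}$.
By Proposition \ref{prop:Howe}, the integral on the right is $\langle\delta_{2n},\delta_{2n}\rangle$.
By Lemma \ref{lem:cell}, the integral of $W$ over the $4nm$ variables $y$ is $Q^{2nm}b_{2n}(h)$.
\end{proof}

\begin{cor}\label{cor:In}
If $\tau$ is tempered, then, as power series in $q^s$,
\[
I_n(s,\tau,\psi)=Q^{2nm+n(n+1)/2}\,\Sh_n(b_{2n}\,\nu^{2s+2m-1}).
\]
\end{cor}

\begin{proof}
For $n=0$ both sides are $1$.
Otherwise apply Proposition \ref{prop:RS} with $\pi=\phi\cong\phi^\vee$.
The coefficients of $\gamma(s,\phi\otimes\tau,\psi)$ are Cauchy integrals of a jointly continuous function, so we may integrate over $\Phi_n^d$ term by term.
Then apply Proposition \ref{prop:Shalika} to each $b_{2n}^{(l)}$.
\end{proof}

\subsection{The Jacquet--Shalika integrals}

For $z,y\in F^k$, put
\[
\bar u(z):=1+\sum_{i=1}^kz_iE_{N,2i},\qquad u(y):=1+\sum_{i=1}^ky_iE_{2i-1,N},
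\]
where the $E_{i,j}$ are the matrix units.
For $W\in\mcW(\tau,\psi)$ and an even function $\varphi\in C_c^\infty(F^k)$ with Fourier transform $\mathcal F\varphi$, put
\begin{align*}
Z(t,W,\varphi)&:=\int_{H_k^+\backslash H_k}\int_{F^k}W\left(\begin{pmatrix}x&0\\0&1\end{pmatrix}\bar u(z)\right)\varphi(z)\,\theta(x)^{-1}\nu(x)^{t-1}\,dz\,dx,\\
Z^*(t,W,\varphi)&:=\int_{H_k^+\backslash H_k}\int_{F^k}W\left(\begin{pmatrix}0&1\\x&0\end{pmatrix}u(y)\right)\mathcal F\varphi(y)\,\theta(x)^{-1}\nu(x)^{t}\,dy\,dx.
\end{align*}
These converge absolutely for $\Re(t)\gg0$ and $\Re(t)\ll0$ respectively, and they extend to rational functions of $q^{t}$.
By \cite[Theorem 3.1]{CM15}, there is a rational function $\gamma_{\JS}(t,\tau,\psi)$ such that
\begin{equation}\label{eq:JS}
Z^*(t,W,\varphi)=\gamma_{\JS}(t,\tau,\psi)\,Z(t,W,\varphi).
\end{equation}

\begin{rem}
We have conjugated the integrals of \cite{JS90,CM15} by the shuffle permutation.
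In these coordinates, the dual integral of \cite{CM15} is $Z(1-t,\rho(w)\widetilde W,\mathcal F\varphi)$, formed with $\psi^{-1}$.
Here $\widetilde W(g)=W(w_N{}^tg^{-1})$, and $w=\diag(w_2,\dots,w_2)\in G_{2k}\subset G_N$.
The substitution $x\mapsto w_{2k}{}^tx^{-1}w$ preserves $H_k$ and inverts $\theta$ and $\nu$.
It turns this integral into $Z^*$.
\end{rem}

\subsection{The computation of the integrals}

We introduce the permutation matrix and the integral
\[
c_n:=\begin{pmatrix}1_{2n}&0&0\\0&0&1_{2m}\\0&1&0\end{pmatrix},\qquad
A_n(t,\tau,\psi):=\int_{H_k^+\backslash H_k}W_\tau\left(\begin{pmatrix}0&1\\x&0\end{pmatrix}c_n\right)\theta(x)^{-1}\nu(x)^t\,dx.
\]
Right multiplication by $c_n$ moves the last column to position $2n+1$.

\begin{prop}\label{prop:FE}
The integral $A_n$ converges absolutely for $\Re(t)\ll0$ and is rational in $q^t$.
We have
\[
A_n(t,\tau,\psi)=Q^{(m-n)/2}\,\gamma_{\JS}(t,\tau,\psi)\,A_m(1-t,\tau^\vee,\psi^{-1}).
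\]
\end{prop}

\begin{proof}
In \eqref{eq:JS}, take $W=\rho(c_n)W_\tau$, and let $\varphi$ be the characteristic function of $(\mfp^M)^n\times\mcO^m$.
Then $\int\varphi=Q^{(m-n)/2}$.
The function $\mathcal F\varphi$ is constant on its support $\mcO^n\times(\mfp^M)^m$, and $\int\mathcal F\varphi=1$.
We have
\begin{align*}
c_n^{-1}\bar u(z)c_n&=1+\sum_{i\leq n}z_iE_{2n+1,2i}+\sum_{i>n}z_iE_{2n+1,2i+1},\\
c_n^{-1}u(y)c_n&=1+\sum_{i\leq n}y_iE_{2i-1,2n+1}+\sum_{i>n}y_iE_{2i,2n+1}.
\end{align*}
On the supports of $\varphi$ and $\mathcal F\varphi$, these matrices lie in $J_N$ and have zero superdiagonal.
So they fix $W_\tau$.
It follows that $Z^*(t,W,\varphi)=A_n(t,\tau,\psi)$, and that
\[
Z(t,W,\varphi)=Q^{(m-n)/2}\int_{H_k^+\backslash H_k}W_\tau\left(\begin{pmatrix}x&0\\0&1\end{pmatrix}c_n\right)\theta(x)^{-1}\nu(x)^{t-1}\,dx.
\]

Consider the involution $g^\iota=w_r{}^tg^{-1}w_r$ of $G_r$.
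It preserves $U_r$, $J_r$ and, for $r=2k$, the group $H_k$.
It inverts $\psi$, $\theta$ and $\nu$.
So $g\mapsto W_\tau(g^\iota)$ is the normalized Howe function in $\mcW(\tau^\vee,\psi^{-1})$.
Moreover,
\[
\left(\begin{pmatrix}x&0\\0&1\end{pmatrix}c_n\right)^{\iota}=\begin{pmatrix}0&1\\x^\iota&0\end{pmatrix}c_m.
\]
The substitution $x\mapsto x^\iota$ turns the last integral into $A_m(1-t,\tau^\vee,\psi^{-1})$.
\end{proof}

\begin{prop}\label{prop:collapse}
For $\Re(t)\ll0$,
\[
A_n(t,\tau,\psi)=Q^{nm-m^2/2}\,\Sh_n(b_{2n}\,\nu^{t+2m}).
\]
\end{prop}

\begin{proof}
Outside a set of measure zero, $H_k^+\backslash H_k$ is parametrized by
\[
x=\begin{pmatrix}0&x'\\h&hY\end{pmatrix},\qquad
x'\in H_m^+\backslash H_m,\quad h\in H_n^+\backslash H_n,\quad Y\in\Mat_{n,m}(A).
\]
This is the open cell for the parabolic subgroup of $\GL_k(A)$ with blocks $(m,n)$.
Its modulus character gives
\[
dx=\nu(x')^{-2n}\nu(h)^{2m}\,dx'\,dh\,dY.
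\]
We also have $\theta(x)=\theta(x')\theta(h)$ and $\nu(x)=\nu(x')\nu(h)$.

In these coordinates,
\[
\begin{pmatrix}0&1\\x&0\end{pmatrix}c_n=\begin{pmatrix}0&1&0\\0&0&x'\\h&0&hY\end{pmatrix}.
\]
Apply Lemma \ref{lem:cell} with $g'=\diag(1,x')$ and $y=(0,Y)$.
The value of $W_\tau$ at this matrix is $\delta_{2m}(x')b_{2n}(h)$ if $Y$ is integral, and $0$ otherwise.
The integral over $Y$ contributes $Q^{nm}$.
By Lemma \ref{lem:Shalika-support} (1), the integral over $x'$ contributes $Q^{-m^2/2}$.
\end{proof}

In particular $A_0=Q^{-k^2/2}$.
So the case $m=0$ of Proposition \ref{prop:FE} gives
\begin{equation}\label{eq:JS-formula}
\gamma_{\JS}(t,\tau,\psi)=Q^{k(k+1)/2}\,\Sh_k(b_{2k}\,\nu^t).
\end{equation}

\section{The reciprocity law and its consequences}

\subsection{Main theorem}\label{subsec:main}

\begin{thm}\label{thm:main}
Let $\tau$ be tempered of dimension $2n+2m+1$ and depth at most $d$.
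For every nontrivial $\psi$, the function $I_n(s,\tau,\psi)$ extends to a rational function of $q^s$, and
\[
I_n(s,\tau,\psi)=\gamma(2s-1,\wedge^2\tau,\psi)\,I_m(\tfrac32-s,\tau^\vee,\psi).
\]
In particular, \eqref{eq:main} holds in the strip $\frac12<\Re(s)<1$, where both integrals are defined.
\end{thm}

\begin{proof}
We may assume that $k=n+m\geq1$.
Choose a number field $E$ having $F$ as a completion.
By Lemma \ref{lem:psi}, we may assume that $\psi$ has level $M$ and is a local component of a character of $\bbA_E/E$.

Corollary \ref{cor:In} and Proposition \ref{prop:collapse} give
\[
I_n(s,\tau,\psi)=Q^{(k^2+n)/2}A_n(2s-1,\tau,\psi).
\]
This proves the rationality.
In the same way, using Lemma \ref{lem:psi},
\[
I_m(\tfrac32-s,\tau^\vee,\psi)=Q^{(k^2+m)/2}A_m(2-2s,\tau^\vee,\psi^{-1}).
\]
Proposition \ref{prop:FE} with $t=2s-1$ now yields
\[
I_n(s,\tau,\psi)=\gamma_{\JS}(2s-1,\tau,\psi)\,I_m(\tfrac32-s,\tau^\vee,\psi).
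\]
Finally, $\gamma_{\JS}(t,\tau,\psi)=\gamma(t,\wedge^2\tau,\psi)$ by Proposition \ref{prop:Artin}.
\end{proof}

\begin{rem}
Here is the smallest example.
Take $F=\Q_2$, $d=0$, $(n,m)=(1,0)$, and $\psi$ of level $1$.
Let $\tau$ be tame and irreducible, with trivial determinant.
Its root number is $w=(-1+\sqrt{-7})/\sqrt8$ for a suitable square root of $-7$, and that of $\wedge^2\tau$ is $\overline w$.
The parameters trivial on inertia have mass $\frac23\sqrt2$ and twisted factor $w^2$.
There is one other tame parameter, of mass $\frac13\sqrt2$.
Its twisted factor is a normalized Gauss sum over $\mathbb F_{64}$, equal to $(3-\sqrt{-7})/4$.
Indeed,
\[
\frac{\sqrt2}3\Bigl(2w^2+\frac{3-\sqrt{-7}}4\Bigr)=\overline w.
\]
\end{rem}

\subsection{Root numbers and conductors}

\begin{cor}\label{cor:root}
Let $\tau$ be an irreducible unitary representation of $W_F$ of dimension $N=2n+2m+1\geq3$.
For integers $c,c'$ with $c+c'=2\Artin(\wedge^2\tau)$,
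\[
E_n(c,\tau)=\varepsilon(\wedge^2\tau)\,E_m(c',\tau^\vee).
\]
In particular, $E_n(c,\tau)=0$ for $c>2\Artin(\wedge^2\tau)$.
\end{cor}

\begin{proof}
Since $\dim\phi<N$, the representation $\phi\otimes\tau$ has no inertia invariants.
The same holds for $\phi'\otimes\tau^\vee$.
It also holds for $\wedge^2\tau$: otherwise $\tau$ would preserve a nondegenerate alternating form up to scalars, although $N$ is odd.
So for $\psi$ of level $0$, every factor in \eqref{eq:main} has the form
\[
\gamma(s,\sigma,\psi)=\varepsilon(\sigma)q^{\Artin(\sigma)(1/2-s)}.
\]

If $\phi$ has a slope $\lambda$ larger than the depth of $\tau$, then $\Artin(\phi\otimes\tau)\geq\lambda$.
Take $d$ larger than $c$, $c'$ and the depth of $\tau$.
Then $\Phi_n^d$ and $\Phi_m^d$ contain the sets over which $E_n(c,\tau)$ and $E_m(c',\tau^\vee)$ are integrated.
Comparing the coefficients of $q^{-cs}$ in \eqref{eq:main}, we get
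\[
q^{3c/4}E_n(c,\tau)=\varepsilon(\wedge^2\tau)\,q^{3(c+c')/4}\,q^{-3c'/4}E_m(c',\tau^\vee).\qedhere
\]
\end{proof}

\begin{rem}
For $m=0$, the corollary says that $E_n(c,\tau)$ is nonzero for exactly one $c$, and that this term determines the conductor and the root number of $\wedge^2\tau$.

For example, let $\Swan(\tau)=1$.
A nonzero slope of $\phi\in\Phi_n$ is at least $\frac1{2n}>\frac1N$.
So $\Artin(\phi\otimes\tau)=2n(N+1)$ holds exactly for the tame $\phi$.
These have total mass $q^{n(n+1)}$, and they satisfy $\varepsilon(\phi\otimes\tau)=\varepsilon(\tau)^{2n}$ by \cite{DH81}.
Hence
\[
\Swan(\wedge^2\tau)=n,\qquad\varepsilon(\wedge^2\tau)=\varepsilon(\tau)^{2n}.
\]
This case is not new; the exterior square factors of simple supercuspidal representations are computed in \cite{YZ19}.
For $p=2$, it gives the adjoint Artin conductor $2(n+1)^2$ for the parameter $\tau\oplus\det\tau$ of a simple supercuspidal representation of $\SO_{2n+2}$.
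This agrees with the formal degree computed in \cite{AHKO}.
\end{rem}

\begin{cor}\label{cor:vanishing}
Let $\tau$ be tempered of depth at most $d$ and of odd dimension less than $2n$.
Then $I_n(s,\tau,\psi)=0$.
\end{cor}

\begin{proof}
By analyticity we may assume that $\Re(s)=\frac12$.
Then $\chi=|\cdot|^{1/2-s}$ is unitary.
Let $\tau'=\tau\oplus\chi^{\oplus2l}$, with $l\geq1$ chosen so that $\dim\tau'=2n+1$.
For $\phi\in\Phi_n$ we have $\gamma(\frac12,\phi,\psi)^2=\det\phi(-1)=1$.
So, by Theorem \ref{thm:main} with $m=0$,
\[
I_n(s,\tau,\psi)=I_n(s,\tau',\psi)=\gamma(2s-1,\wedge^2\tau',\psi).
\]
The summand $\chi^2$ of $\wedge^2\tau'$ contributes $\gamma(0,\mathbf 1,\psi)=0$.
The other summands are tempered, so they contribute no pole on the imaginary axis.
\end{proof}

\subsection{Characterization of the endoscopic lifts}

Let $n\geq1$.
Let $T$ be the compact space of tempered representations of $G_{2n}$ with trivial central character and depth at most $d$.
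It contains $\Phi_n^d$.

\begin{thm}\label{thm:unique}
Let $\mu$ be a finite complex Borel measure on $T$.
Suppose that
\[
\int_T\gamma(s,\pi\otimes\tau,\psi)\,d\mu(\pi)=\gamma(2s-1,\wedge^2\tau,\psi)\qquad(\Re(s)<1)
\]
for all tempered $\tau$ of dimension $N=2n+1$ and depth at most $d$.
Then $\mu$ is supported on $\Phi_n^d$ and equals $\mu_{n,\psi}$ there.
\end{thm}

\begin{proof}
Let $\lambda$ be the image of $\mu-\mu_{n,\psi}|_{\Phi_n^d}$ under $\pi\mapsto\pi^\vee$.
By Theorem \ref{thm:main}, it annihilates all the functions $\gamma(s,\pi^\vee\otimes\tau,\psi)$.
This property does not depend on $\psi$, so we take $\psi$ of level $M$.
Put
\[
\omega(h):=\int_T\overline{W_\pi(h)}\,d\lambda(\pi),\qquad g_h:=\begin{pmatrix}0&1\\h&0\end{pmatrix}\qquad(h\in G_{2n}).
\]
The integrand is continuous by Proposition \ref{prop:Shalika}.
For a Howe function $W$ on $G_N$, put
\[
L_l(W):=\int_{U_{2n}\backslash\{|\det h|=q^l\}}W(g_h)\,\omega(h)\,dh.
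\]
By Section \ref{subsec:cell}, $L_l$ is a finite combination of evaluations.
So $L_l=\langle\,\cdot\,,f\rangle$ for a Howe function $f$ of compact support modulo $U_N$.
By Proposition \ref{prop:RS}, $L_l(W_\tau)=0$ for all our $\tau$.
Hence $f$ is orthogonal to the Whittaker model of every tempered representation.
The Plancherel formula for Whittaker functions \cite{Del13} gives $f=0$, so $L_l=0$.

Suppose that $\omega(h)\neq0$.
As $\omega$ is invariant under the center, we may assume that $h^{-1}$ is integral.
An equality $ug_h=g_{h'}j$, with $u=\left(\begin{smallmatrix}1&z\\0&u'\end{smallmatrix}\right)\in U_N$ and $j\in J_N$, means that
\[
j=\begin{pmatrix}h'^{-1}u'h&0\\zh&1\end{pmatrix}.
\]
So it forces $h'\in U_{2n}hJ_{2n}$, and it forces $z$ to have entries in $\mfp^M$.
When $h'=h$, it also gives $\psi(u)=\psi(u')=\psi(j)$, because $\omega(h)\neq0$.
Hence there is a Howe function $W$ supported on $U_Ng_hJ_N$ with $W(g_h)=1$.
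For $q^l=|\det h|$, the number $L_l(W)$ is a positive multiple of $\omega(h)$.
This is a contradiction, so $\omega=0$.

For $\xi$ in the Hecke algebra of $(J_{2n},\psi)$, we have $\Tr\pi(\xi)=\int\xi W_\pi$.
This is a finite combination of values of $W_\pi$.
The functions $\pi\mapsto\Tr\pi(\xi)$ form a unital algebra of continuous functions on $T$, which is stable under complex conjugation and separates points.
Since $\omega=0$, the measure $\lambda$ annihilates this algebra.
By the Stone--Weierstrass theorem, $\lambda=0$.
\end{proof}

\appendix

\section{On the Jacquet--Shalika gamma factor}\label{sec:appendix}

We deduce the comparison of $\gamma$-factors used in Theorem \ref{thm:main} from the case of principal series.
The argument is a standard globalization, and we claim no novelty for it.
Compare \cite[Section 2]{Duh19} for the even case, and see also \cite{Rag26}.

Let $N\geq3$ be odd.
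Let $E$ be a number field, $\Psi$ a nontrivial character of $\bbA_E/E$, and $v_0$ a place with $E_{v_0}=F$.
Suppose that $\psi=\Psi_{v_0}$ has level $d+1$.

\begin{prop}\label{prop:Artin}
For every irreducible generic representation $\tau$ of $G_N$ of depth at most $d$,
\[
\gamma_{\JS}(t,\tau,\psi)=\gamma(t,\wedge^2\tau,\psi).
\]
\end{prop}

\begin{proof}
We use three known results.
\begin{enumerate}
\item[(a)]
For a cuspidal automorphic representation $\Pi$ of $\GL_N(\bbA_E)$, the global Jacquet--Shalika integral is an Euler product and satisfies \eqref{eq:JS} with factor $1$.
Its unramified factors are $L(t,\wedge^2\Pi_v)$ (\cite{JS90}; see also \cite{CM15}).
\item[(b)]
For a principal series over any local field of characteristic $0$, the local integrals are not identically zero, and they satisfy \eqref{eq:JS} with the Artin factor of $\wedge^2$ \cite{JLST}.
\item[(c)]
The exterior square $L$-function of $\Pi$ satisfies its functional equation with the Artin local factors \cite{Sha90,CST17}.
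\end{enumerate}
If $v$ is archimedean or $\Pi_v$ is unramified, then $\Pi_v$ is a quotient of a principal series, with the same Whittaker model.
So (a), (b) and (c) give
\begin{equation}\label{eq:product}
\prod_{v<\infty,\ \Pi_v\text{ ramified}}\frac{\gamma_{\JS}(t,\Pi_v,\Psi_v)}{\gamma(t,\wedge^2\Pi_v,\Psi_v)}=1.
\end{equation}

We produce $\Pi$ by Poincar\'e series, as in \cite[Section 5]{Sha90}.
Fix a finite place $v_1\neq v_0$.
At each finite place $v$, choose a nonzero $f_v\in\cInd_{U_N(E_v)}^{\GL_N(E_v)}\Psi_v$, equal to the standard function for almost all $v$.
We take $f_v$ to be spherical for $v\neq v_0,v_1$, and $f_{v_1}$ to lie in a fixed supercuspidal Bernstein component.
Let $f=f_\infty\otimes\bigotimes_vf_v$, where $f_\infty$ is smooth with small support modulo $U_N(E\otimes\mathbb R)$.
The series
\[
g\mapsto\sum_{\gamma\in U_N(E)\backslash\GL_N(E)}f(\gamma g)
\]
is compactly supported on $\GL_N(E)\backslash\GL_N(\bbA_E)$, and it is cuspidal because of $f_{v_1}$.
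If the support of $f_\infty$ is small enough, exactly one term is nonzero at a suitable $g$.
So the series pairs nontrivially with some cuspidal $\Pi$.
This $\Pi$ is unramified at the finite places other than $v_0,v_1$, and $\Pi_{v_1}$ lies in the chosen component.

First take $f_{v_0}$ spherical.
Then \eqref{eq:product} shows that the two factors agree for $\Pi_{v_1}$.
They then agree on its whole component, since an unramified twist only translates $t$.
Consequently, for any choice of $f_{v_0}$, they agree for $\Pi_{v_0}$.

Next let $z\neq0$ be an element of the Bernstein center of $G_N$ supported on the component of $\tau$.
Every cuspidal support carries a generic representation, so we can take $f_{v_0}\neq0$ in the image of $z$.
Then $z(\Pi_{v_0})\neq0$.
Hence the cuspidal supports of the generic representations for which the two factors agree are Zariski dense in this component.

Finally, write $\tau$ as a quotient of $X_{\chi_0}$, where $X_\chi$ is the family of representations induced from the unramified twists of a supercuspidal representation.
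The Jacquet integral on $X_\chi$ is polynomial in $\chi$ and nowhere zero \cite{CS80}.
By Proposition \ref{prop:Howe}, a suitable flat section gives Howe functions $W_\chi$, whose values are polynomial in $\chi$, with $W_{\chi_0}=W_\tau$.
Where $X_\chi$ is irreducible and $W_\chi(1)\neq0$, its normalized Howe function is $W_\chi/W_\chi(1)$.

By \eqref{eq:JS-formula} and Section \ref{subsec:cell}, each coefficient of $\gamma_{\JS}$, as a series in $q^t$, is a fixed finite combination of values of the normalized Howe function.
So it is a rational function of $\chi$ which is regular at $\chi_0$.
The Artin factor depends only on the cuspidal support, and its coefficients are regular functions of $\chi$.
The two sets of coefficients agree on a Zariski dense set, hence at $\chi_0$.
\end{proof}

\end{document}
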